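\documentclass[reqno,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}

\title{The final state problem for the defocusing cubic Schr\"odinger equation and Adamyan--Arov--Krein theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ozawa showed that every small smooth profile $W$ is the final state of a solution of the cubic Schr\"odinger equation on the line. We ask, in the defocusing case, which profiles occur and whether the profile determines the solution. Every $W\in H^s$, $s>0$, of any size, is shown to be a final state. We then work in a class containing all solutions with $|x|^\sigma u(0)\in L^2$ for some $\sigma>0$. There uniqueness is equivalent to a regularity condition from Adamyan--Arov--Krein (AAK) theory. It holds if $W$ is bounded, and also if $|x|^{1/2}u(0)\in L^2$. It fails in general: we exhibit two solutions with disjointly supported initial values whose difference tends to zero in $L^2$. The weight $|x|^{1/2}$ is therefore optimal. We also find the sharp constant in a growth condition on $|W|$ that forces uniqueness.
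\end{abstract}

\section{Introduction}

For $q\in L^2(\R)$ let $u$ be the global solution of
\begin{equation}\label{nls}
iu_t+u_{xx}=2|u|^2u,\qquad u(0)=q,
\end{equation}
constructed by Tsutsumi \cite{Ts}. It conserves the $L^2$ norm and depends continuously on $q$. Put $v_t(\xi)=\sqrt{2t}\,e^{-it\xi^2}u(t,2t\xi)$ for $t>0$. A function $W\in L^2$ is the \emph{final state} of $u$ if
\begin{equation}\label{fs}
\big\|v_t-We^{-i|W|^2\log t}\big\|_2\to0,\qquad t\to+\infty .
\end{equation}
A solution has at most one final state. The \emph{final state problem} is to find all $u$ with a given $W$. We write $q\in L^{2,\sigma}$ if $(1+|x|)^\sigma q\in L^2$. The scaling of \eqref{nls} singles out $\sigma=1/2$ for $q$, and the Sobolev exponent $s=1/2$ for $W$.

Ozawa \cite{Oz} solved the problem for small smooth $W$. Hayashi and Naumkin \cite{HN} reached small $W\in H^s$, $s>1/2$; see also \cite{IT,CQ,SWu}. Large regular profiles were treated by Kawamoto and Mizutani \cite{KM}. In these constructions uniqueness typically refers to solutions that approach the profile at a prescribed rate. Inverse scattering gives the final state of a solution with $q\in H^1\cap L^{2,1}$ \cite{ZM,DZ}, and in that class the final state determines $q$. Recently X.~Chen \cite{Ch} obtained, for every $q\in L^2$, an asymptotic representation with a more general phase. He also showed that the classical fixed-profile asymptotics can fail in $L^2$.

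Thus two questions remain: does a solution exist for $W\in H^s$ with $s\le1/2$, and is it determined by $W$? The defocusing equation has no solitons that could be hidden from the radiation, so one might expect uniqueness. This is not the case.

\begin{theorem}\label{main}
The solutions $u_k$, $0\le k\le1$, with initial values
\begin{equation}\label{qk}
q_k(x)=\frac{k}{1+k|x|}\,\one_{x<0}-\frac{1-k}{1+(1-k)x}\,\one_{x>0}
\end{equation}
have a common final state, which lies in $H^s$ for every $s<1/2$. In particular $\|u_k(t)-u_l(t)\|_2\to0$ as $t\to\pm\infty$.
\end{theorem}

Note that $q_0$ and $q_1$ have disjoint supports.

The approach comes from the work of Golinskii, Kheifets, Peherstorfer and Yuditskii \cite{GKPY} on CMV matrices. They study inverse scattering in the whole Szeg\"o class through a Hilbert space built on a Hankel operator. The obstruction to uniqueness is an Arov-singular factor, and the condition of the Strong Szeg\"o Theorem excludes it. We show that the same obstruction governs \eqref{fs}.

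We call a solution \emph{tame} if its scattering data satisfy a weak H\"older condition at almost every point (Definition \ref{tame}). All solutions with $q\in L^{2,\sigma}$, $\sigma>0$, are tame. The results are as follows.
\begin{itemize}
\item Every $W\in H^s$, $s>0$, is the final state of a tame solution. There is only one such solution if and only if an explicit AAK identity holds (Theorem \ref{fsp}).
\item The identity holds if $W$ is bounded, and more generally if
\begin{equation}\label{dexp}
\int\exp\big(\varepsilon e^{\pi|W|^2}\big)\frac{d\xi}{1+\xi^2}<\infty\quad\text{for some }\varepsilon>0 .
\end{equation}
The constant $\pi$ cannot be lowered (Theorem \ref{sharp}).
\item The map $q\mapsto W$ is one to one on $L^{2,\sigma}$, $\sigma>0$, exactly when $\sigma\ge1/2$ (Theorem \ref{crit}).
\end{itemize}
No smallness and no rate of convergence is assumed.

That inverse scattering itself may fail to be unique is well known; see \cite{ADM} for Schr\"odinger operators and \cite{VY,TT} for discrete ones. The new points are its effect on the dynamics, the existence theorem for rough profiles, and the two sharp thresholds. The last of these is derived, at the end of the paper, from Widom's determinant formula.

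\section{From the potential to the scattering data}

We write $H^2_\pm$ for the Hardy spaces of the two half-planes, $P_-$ for the projection onto $H^2_-$, $N^+$ for the Smirnov class in $\C_+$, and $dP_z$ for harmonic measure. Matrices carry the Hilbert--Schmidt norm. A function of $N^+$ with boundary values in $L^1(dP_i)$ is their Poisson integral. If the conjugate boundary values also belong to $N^+$, the function is constant; we refer to this as the \emph{Liouville argument}. For $0\le\nu\in L^1$ let
\[
[\nu](z)=\exp\Big(-i\int\frac{\nu(\xi)\,d\xi}{\xi-z}\Big).
\]
This is an outer function with modulus $e^{\pi\nu}$ on $\R$, and $y\log[\nu](iy)\to\int\nu$ as $y\to\infty$.

Consider the Dirac system
\begin{equation}\label{dirac}
\psi'=\begin{bmatrix}iz/2&q\\ \bar q&-iz/2\end{bmatrix}\psi .
\end{equation}
For $z\in\C_+$ let $f_+(x,z)=\psi_2/\psi_1$ for the solution that is square integrable at $+\infty$. Let $f_-(x,z)=\psi_1/\psi_2$ for the one that is square integrable at $-\infty$. Put $M_+=\int_x^\infty|q|^2$ and $M_-=\int_{-\infty}^x|q|^2$. The reflection $q(x)\mapsto-\overline{q(-x)}$ interchanges the two signs.

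\begin{theorem}[Sylvester--Winebrenner, Denisov; see \cite{SW,De,BG}]\label{sw}
For fixed $x$, the map $q|_{(x,\infty)}\mapsto f_+$ is a bijection of $L^2(x,\infty)$ onto the set of analytic $f:\C_+\to\mathbb D$ with $\log(1-|f|^2)\in L^1(\R)$. Convergence in $L^2$ implies convergence of the boundary values in measure. The function $\nu_+=-\frac1{2\pi}\log(1-|f_+|^2)$ has integral $M_+$.
\end{theorem}

Set $a_\pm=[\nu_\pm]$, $b_\pm=f_\pm a_\pm$, and
\[
\Psi=[p_+,p_-]=\begin{bmatrix}a_+&b_-\\ b_+&a_-\end{bmatrix},\qquad a=\det\Psi,\qquad B=b_-\bar a_+-a_-\bar b_+ .
\]
With $\sigma_1=\left[\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right]$, write $p^\sharp=\sigma_1\bar p$ for vectors and $X^\sharp=\sigma_1\bar X\sigma_1$ for matrices. On $\R$ we have $|a_\pm|^2-|b_\pm|^2=1$. Hence $|a|^2-|B|^2=1$ and
\begin{equation}\label{rel}
p_-=a\,p_+^\sharp+Bp_+,\qquad p_+=a\,p_-^\sharp-\bar Bp_- .
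\end{equation}
The first relation can be written as
\begin{equation}\label{N}
\Psi=N\begin{bmatrix}1&B\\0&a\end{bmatrix},\qquad N=[p_+,p_+^\sharp]=N^\sharp .
\end{equation}
The function $a=a_+a_-(1-f_+f_-)$ is outer, and $f_\pm(iy)=o(y^{-1/2})$ because $f_\pm\in H^2_+$. Therefore
\begin{equation}\label{trace}
a=[\nu],\qquad \nu=\frac1{2\pi}\log(1+|B|^2),\qquad \int\nu=\|q\|_2^2 .
\end{equation}

For Schwartz $q$ the columns of $\Psi\diag(e^{izx/2},e^{-izx/2})$ are the Jost solutions, and the following facts are classical \cite{FT}. The function $a$ does not depend on $x$. Along a solution of \eqref{nls} it does not depend on $t$ either, and
\begin{equation}\label{evol}
B=e^{i(x\xi-t\xi^2)}\,b(\xi).
\end{equation}
If $q_n\to q$ in $L^2$, then the corresponding $\nu_\pm$ converge in $L^1$ by Theorem \ref{sw}. So the matrices $\Psi$ converge locally in measure, by Kolmogorov's inequality. Consequently these facts hold for all $q\in L^2$.

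We call $b$ the \emph{scattering data} of $q$, and denote by $\cF(b)$ the set of all $q\in L^2$ with data $b$. The reflection above replaces $b$ by $-\bar b$.

\begin{lemma}\label{hardy}
For every $x$,
\begin{align}
\int\|\Psi/a\|^2dP_z&\le2\Re G(z),\qquad G=\frac{1+f_+f_-}{1-f_+f_-},\label{h1}\\
\int\frac{|a_+-1|^2+|b_--B|^2}{|a|^2}\,d\xi&\le2\pi M_+,\label{h2}
\end{align}
with equality in \eqref{h2} if $a$ is bounded. Moreover $(\Psi-I)/a$ and $1/a-1$ belong to $H^2_+$, and
\begin{equation}\label{h3}
\|(\Psi-I)/a\|_2+\|1/a-1\|_2+\|b/a\|_2\le C\|q\|_2 .
\end{equation}
\end{lemma}

\begin{proof}
The positive harmonic function $\Re G$ dominates the Poisson integral of its boundary values. These are $(|a_+|^2+|b_-|^2)/|a|^2=\frac12\|\Psi/a\|^2$, which proves \eqref{h1}. In particular $a_-/a$ is a Poisson integral. Since $G+1=2a_+a_-/a$, the function
\[
h=\Re G+1-2\Re\frac{a_-}a=2\Re\frac{(a_+-1)a_-}{a}
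\]
also dominates the Poisson integral of its boundary values. By \eqref{rel}, $a_++\bar Bb_-=a\bar a_-$, so these values are the integrand of \eqref{h2}. Now $\pi y\,dP_{iy}\uparrow d\xi$ and $y\,h(iy)\to2M_+$, which gives \eqref{h2}. If $a$ is bounded, then $G\in L^1(dP_i)$ by \eqref{h1}, and equality holds.

Finally, $|b/a|^2\le2\pi\nu$. Also $|1/a-1|^2\le2\Re(1-1/a)$, and the right side has integral $2\pi\|q\|_2^2$ by the same limit. Together with \eqref{h2} and its reflection this proves \eqref{h3}.
\end{proof}

\begin{proposition}\label{comp}
Let $q_n\in\cF(b_n)$. Suppose that $b_n\to b$ a.e.\ and $\nu_n\to\nu$ in $L^1$. Then there is $q\in\cF(b)$ such that $M_+(q)\le\liminf M_+(q_n)$ at $x=0$. In particular, $\cF(b)\ne\emptyset$ whenever $\log(1+|b|^2)\in L^1$.
\end{proposition}

\begin{proof}
Pass to a subsequence that realizes the lower limit, and along which $a_n\to a=[\nu]$ a.e.\ and $(\Psi_n-I)/a_n\to Y$ weakly in $H^2_+$. Then $\Psi_n\to\Psi:=I+aY$ locally uniformly in $\C_+$. Hence $\det\Psi=a$, $|a_\pm|\ge1$ and $|b_\pm|\le|a_\pm|$ in $\C_+$.

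By Egorov's theorem the relations \eqref{rel}, with $B=b$, pass to the weak limit. Taking determinants in them gives $|a_\pm|^2-|b_\pm|^2=1$ on $\R$, and then $b=b_-\bar a_+-a_-\bar b_+$.

The functions $a_\pm$ lie in $N^+$ and have bounded reciprocals, so they are outer. They tend to $1$ at $i\infty$, and $y\log|a_\pm(iy)|\le\liminf M_\pm(q_n)$. Theorem \ref{sw}, applied to $b_\pm/a_\pm$, now produces $q$.

For the last assertion approximate $\sqrt\nu\,b/|b|$ in $L^2$ and a.e.\ by functions in $C_c^\infty$. This yields $b_n\in C_c^\infty$ as above, and such $b_n$ are the data of Schwartz potentials \cite{FT}.
\end{proof}

\section{AAK theory and uniqueness of the potential}

In this section $x=0$. For $\rho\in L^2$ with $|\rho|<1$ a.e., let $\cH_\rho F=P_-(\rho F)$ be the Hankel operator from $H^2_+$ to $H^2_-$. Following \cite{AAK,GKPY}, put
\[
\mu(\rho)=\frac1{2\pi}\lim_{r\uparrow1}\big\langle(I-r^2\cH_\rho\cH_\rho^*)^{-1}P_-\rho,\,P_-\rho\big\rangle .
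\]

\begin{definition}
The data $b$ are \emph{regular} if $\mu(b/a)+\mu(-\bar b/a)=\int\nu$.
\end{definition}

The next statement is a continuous version of the criteria in \cite{VY} and \cite[Section 3]{GKPY}.

\begin{theorem}\label{aak}
The minimum of $M_+$ on $\cF(b)$ equals $\mu(b/a)$ and is attained at exactly one point. The set $\cF(b)$ consists of one point if and only if $b$ is regular.
\end{theorem}

\begin{proof}
Let $\rho=b/a$ and $\cH=\cH_\rho$. Consider the Hilbert space of pairs of measurable functions with the norm
\[
\|(F_1,F_2)\|_\rho^2=\int(1-|\rho|^2)|F_1|^2+|F_2+\rho F_1|^2 .
\]
Let $\check M$ be the closure of $H^2_+\oplus H^2_-$ in it. On $H^2_+\oplus H^2_-$,
\begin{equation}\label{form}
\|(F_1,F_2)\|_\rho^2=\|F_1+\cH^*F_2\|_2^2+\langle(I-\cH\cH^*)F_2,F_2\rangle .
\end{equation}
For $q\in\cF(b)$ put $X=(a_+-1,\bar b_+)$. By \eqref{rel},
\[
X_1+\bar\rho X_2=\overline{a_-/a-1}\in H^2_-,\qquad X_2+\rho X_1=b_-/a-\rho,\qquad b_-/a\in H^2_+ .
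\]
Hence $\|X\|_\rho^2\le2\pi M_+$ by \eqref{h2}, and
\[
\langle X,(F_1,F_2)\rangle_\rho=-\langle P_-\rho,F_2\rangle\qu\text{for }(F_1,F_2)\in H^2_+\oplus H^2_- .
\]
So the projection $\check X$ of $X$ onto $\check M$ depends only on $\rho$. By \eqref{form} and the spectral theorem, $\|\check X\|_\rho^2=2\pi\mu(\rho)$. Thus $M_+\ge\mu(\rho)$. Equality forces $X=\check X$, which determines $p_+$, then $p_-$ by \eqref{rel}, and then $q$.

If $a$ is bounded, then $X\in H^2_+\oplus H^2_-$, and Lemma \ref{hardy} gives
\begin{equation}\label{mass}
\|X\|_\rho^2=2\pi M_+=2\pi\mu(\rho).
\end{equation}
In general put $\nu_r=-\frac1{2\pi}\log(1-r^2|\rho|^2)$, and take $q_r$ with data $r\rho\,[\nu_r]$. By \eqref{mass}, $M_+(q_r)=\mu(r\rho)\le\mu(\rho)$. Proposition \ref{comp}, applied along a suitable sequence $r\uparrow1$, shows that the value $\mu(\rho)$ is attained.

By reflection, $\min M_-=\mu(-\bar b/a)$. Since $M_++M_-=\int\nu$ on $\cF(b)$, the last assertion follows.
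\end{proof}

For $q,\tilde q\in\cF(b)$ consider the quotient
\begin{equation}\label{theta}
\Theta=\tilde\Psi\Psi^{-1}=(\tilde\Psi/a)\adj\Psi .
\end{equation}
Its entries lie in $N^+$, and $\Theta(iy)\to I$. By \eqref{N}, $\Theta=\Theta^\sharp$ on $\R$. Thus $q=\tilde q$ as soon as $\Theta$ is constant.

\begin{theorem}\label{david}
If $\int e^{\varepsilon|a|}dP_i<\infty$ for some $\varepsilon>0$, then $b$ is regular.
\end{theorem}

\begin{proof}
Let $F$ be one of the functions $\Theta_{11}+\Theta_{22}$, $i(\Theta_{11}-\Theta_{22})$, $\Theta_{12}+\Theta_{21}$, $i(\Theta_{12}-\Theta_{21})$. Then $F\in N^+$ is real on $\R$. By \eqref{h1}, $|F|\le g|a|$ with $g\in L^1(dP_i)$. Separating the set where $|F|\le e^{\varepsilon|a|}$, we get
\begin{equation}\label{llog}
\frac{|F|}{\log(e+|F|)}\le e^{\varepsilon|a|}+\frac g\varepsilon\in L^1(dP_i).
\end{equation}

Suppose that $F$ is not constant, and choose $z_0$ with $\Im F(z_0)\ne0$. The Green function $\gamma$ of $\C\setminus[-1,1]$ with pole at infinity is a constant plus an average of the functions $\log|w-s|$, $s\in[-1,1]$. Therefore, for $\lambda>0$,
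\[
\gamma(F(z_0)/\lambda)\le\int\gamma(F/\lambda)\,dP_{z_0}\le\int_{|F|>\lambda}\log\frac{2|F|}\lambda\,dP_{z_0}.
\]
As $\lambda\to\infty$, the left side is asymptotic to $|\Im F(z_0)|/\lambda$. Integrate against $d\lambda/\log\lambda$ over $(e,\infty)$. The left side gives $\infty$. The right side is finite by Fubini's theorem and \eqref{llog}, since
\[
\int_e^{T}\frac{\log(2T/\lambda)}{\log\lambda}\,d\lambda\le \frac{CT}{\log T},\qquad T>e .
\]
So all four functions are constant, and $q=\tilde q$.
\end{proof}

\begin{remark}
The case of bounded $a$ is classical; for the discrete version see \cite{TT}. Liouville theorems for real functions of $N^+$ under size conditions go back to Aleksandrov \cite{Al}. The hypothesis of Theorem \ref{david} is modelled on David's condition for the Beltrami equation \cite{Da}.
\end{remark}

\section{From the scattering data to the final state}

\begin{definition}\label{tame}
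A measurable function $g$ is \emph{tame} if for a.e.\ $\xi_0$ there is $\alpha>0$ such that
\[
\int_{\xi_0-y}^{\xi_0+y}\min\big(1,|g(\xi)-g(\xi_0)|\big)\,d\xi=O(y^{1+\alpha}),\qquad y\to0 .
\]
A solution of \eqref{nls} is \emph{tame} if the functions $a$ and $b$ of its initial value are tame.
\end{definition}

We need the formula of Zakharov and Manakov \cite{ZM,DZ} for every element of $\cF(b)$, including the case of non-regular $b$. It serves here as a tool.

\begin{theorem}\label{zm}
For a tame solution the limit
\begin{equation}\label{Phi}
\Phi(\xi)=\lim_{y\to0}\Big(\int\frac{|h|\,\nu(\xi+h)}{h^2+y^2}\,dh+2\nu(\xi)\log y\Big)
\end{equation}
exists a.e., and the solution has the final state
\begin{equation}\label{W}
W=\frac{e^{-i\pi/4}}{\sqrt{2\pi}}\,2^{-i\nu}e^{-\pi\nu/2}\,\Gamma(1+i\nu)\,e^{-i\Phi}\,b,\qquad |W|^2=\nu .
\end{equation}
\end{theorem}

The proof runs the Liouville argument approximately. It compares $\Psi$ with the parabolic cylinder model of Its \cite{Its}.

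Let $U_m(\zeta)=e^{\zeta^2/4}D_m(\zeta)$, where $D_m$ is the parabolic cylinder function. By \cite[\S16.5]{WW}, $U_m(\zeta)=\zeta^m(1+O(\zeta^{-2}))$ for $|\arg\zeta|\le\pi/2$, and
\begin{equation}\label{conn}
U_m(\zeta)=e^{i\pi m}U_m(-\zeta)+\frac{\sqrt{2\pi}}{\Gamma(-m)}e^{i\pi(m+1)/2}e^{\zeta^2/2}U_{-m-1}(-i\zeta).
\end{equation}
It follows from these formulas and their conjugates that $U_m$ is bounded in $|\arg\zeta|\le3\pi/4$ when $\Re m\in\{0,-1\}$. For $\kappa\in\C$ put $\nu_0=|\kappa|^2$, $\zeta=\sqrt2e^{-i\pi/4}z$ and
\[
\Psi^0(z)=[p^0_+,p^0_-]=e^{\pi\nu_0/4}
\begin{bmatrix}U_{i\nu_0}(-i\zeta)&\kappa U_{-1-i\nu_0}(\zeta)\\ -\bar\kappa U_{-1+i\nu_0}(-i\zeta)&U_{-i\nu_0}(\zeta)\end{bmatrix}.
\]
This matrix is bounded in $\overline{\C_+}$. For real $z$ we have $\overline{-i\zeta}=-\zeta$. So \eqref{conn}, with $m=-1-i\nu_0$ and $m=-i\nu_0$, says that
\begin{equation}\label{model}
p^0_-=A\,p_+^{0\sharp}+\beta e^{-iz^2}p^0_+,\qquad A=e^{\pi\nu_0},\qquad\beta=\frac{\sqrt{2\pi}\,e^{\pi\nu_0/2}}{\Gamma(1+i\nu_0)}\,\kappa .
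\end{equation}
Here $|\beta|^2=A^2-1$, so every $\beta\in\C$ occurs for exactly one $\kappa$. As $R\to\infty$,
\begin{equation}\label{masy}
\begin{split}
\Psi^0(iR)&=e^{\pi\nu_0/2}\diag\big((\sqrt2R)^{i\nu_0},(\sqrt2R)^{-i\nu_0}\big)+O(R^{-1}),\\
\frac{\Psi^0_{12}(iR)}{\Psi^0_{22}(iR)}&=\frac{\kappa e^{-i\pi/4}}{\sqrt2R}\big(1+O(R^{-2})\big).
\end{split}
\end{equation}

Fix $\xi_0\in\R$. In the rest of the section $\Psi_t$ and $f_\pm$ refer to the potential $u(t)$ at the point $x=2t\xi_0$. Put $\theta=2t\xi_0\xi-t\xi^2$, so that $B=e^{i\theta}b$.

\begin{lemma}\label{weak}
Let $\delta_\pm=[\nu\one_{\pm(\xi-\xi_0)>0}]$. For every $L^2$ solution, $\Psi_t\to\diag(\delta_+,\delta_-)$ locally uniformly in $\C_+$ as $t\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{h3} we may pass to a sequence along which $(\Psi_t-I)/a\to Y$ weakly in $H^2_+$. Let $p_\pm$ be the columns of $I+aY$.

For $g\in C_c^\infty(-\infty,\xi_0)$, integration by parts gives $|\int ge^{i\theta+is\xi}d\xi|\le C/(t+s)$ for $s\ge0$, $t\ge1$. By the Paley--Wiener theorem and density, $\int ge^{i\theta}F_t\to0$ whenever $g\in L^2(-\infty,\xi_0)$ and $F_t$ is bounded in $H^2_+$. Also $\int ge^{i\theta}\to0$ for $g\in L^1(-\infty,\xi_0)$.

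Integrate the first relation in \eqref{rel} over bounded subsets of $(-\infty,\xi_0)$ on which $a$ is bounded. In the limit we obtain $p_-=ap_+^\sharp$ there. In the same way the second relation gives $p_+=ap_-^\sharp$ on $(\xi_0,\infty)$.

Since $a=\delta_+\delta_-$, both statements read $p_-/\delta_-=(p_+/\delta_+)^\sharp$. The length of this vector is $|p_-/a|$ to the left of $\xi_0$ and $|p_+/a|$ to the right, so it lies in $L^2(dP_i)$. By the Liouville argument $p_\pm/\delta_\pm$ are constant. Their values are found at $i\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{zm}]
Let $\xi_0$ be a Lebesgue point of $\nu$ at which the condition of Definition \ref{tame} holds for $a$ and $b$, and at which $|a|^2=1+|b|^2=e^{2\pi\nu}$. Splitting the line into dyadic intervals around $\xi_0$, we get, for some $\alpha>0$ and all $y\le1$,
\begin{equation}\label{osc}
\int\omega\,dP_{\xi_0+iy}\le Cy^{2\alpha},\qquad\omega=\min\big(1,|a-a(\xi_0)|+|b-b(\xi_0)|\big).
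\end{equation}
In Steps 1--3 constants may depend on $\xi_0$, but not on $t$.

\emph{Step 1: an almost constant quotient.} Take the model with $\beta=e^{it\xi_0^2}b(\xi_0)$. Then $\nu_0=\nu(\xi_0)$, and $\kappa=e^{it\xi_0^2}\kappa_0$ with $\kappa_0$ independent of $t$. Choose $c$ with $c^2=a(\xi_0)/A$, so that $|c|=1$, and put
\[
\Theta_t(z)=\frac c{a(z)}\,\Psi_t(z)\adj\Psi^0\big(\sqrt t(z-\xi_0)\big).
\]
By \eqref{N} and \eqref{model}, on $\R$ we have
\[
\Theta_t=N\begin{bmatrix}cA/a&ce^{i\theta}(b-b(\xi_0))/a\\0&c\end{bmatrix}\adj N^0,
\]
where $N^0=N^{0\sharp}$ is bounded. Note that $|cA/a-\bar c|=|a-a(\xi_0)|/|a|$. Also $\|\Theta_t\|\le C\|\Psi_t/a\|$. Together these give
\[
\|\Theta_t-\Theta_t^\sharp\|\le C\,\omega\,\|\Psi_t/a\| .
\]
The harmonic function $\Theta_t-\Theta_t^\sharp$ is the Poisson integral of its boundary values, and its $z$-derivative is $\Theta_t'$. If $|f_\pm(\xi_0+iy)|\le1/2$, then \eqref{h1}, \eqref{osc} and the Cauchy--Schwarz inequality yield $\|\Theta_t'(\xi_0+iy)\|\le Cy^{\alpha-1}$. Hence, if $|f_\pm(\xi_0+iy)|\le1/2$ for $y_1\le y\le y_0\le1$, then
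\begin{equation}\label{const}
\|\Theta_t(\xi_0+iy_1)-\Theta_t(\xi_0+iy_0)\|\le Cy_0^\alpha .
\end{equation}

\emph{Step 2: its value.} For fixed $y$, Lemma \ref{weak} and \eqref{masy} give
\begin{equation}\label{val}
\Theta_t(\xi_0+iy)=\Delta(y)J_t+o(1),\qquad t\to\infty,
\end{equation}
where
\begin{gather*}
J_t=\diag\big((2t)^{-i\nu_0/2},(2t)^{i\nu_0/2}\big),\\
\Delta(y)=c\,e^{\pi\nu_0/2}\diag\Big(\frac{y^{-i\nu_0}}{\delta_-(\xi_0+iy)},\frac{y^{i\nu_0}}{\delta_+(\xi_0+iy)}\Big).
\end{gather*}
By Lemma \ref{weak}, \eqref{const} applies to fixed $y_1<y_0$ when $t$ is large. So $\Delta(0)=\lim_{y\to0}\Delta(y)$ exists. It is unitary, because $|\delta_\pm(\xi_0+iy)|\to e^{\pi\nu_0/2}$ at a Lebesgue point. The argument of $\Delta_{11}(y)/\Delta_{22}(y)$ is minus the bracket in \eqref{Phi}. Thus $\Phi(\xi_0)$ exists, and $\Delta_{11}(0)/\Delta_{22}(0)=e^{-i\Phi(\xi_0)}$.

\emph{Step 3: recovering the solution.} Let $\Lambda_t^2$ be the centered Hardy--Littlewood maximal function of $|v_t|^2$. Fix $L\ge1$ and consider only times with $\Lambda_t(\xi_0)\le L$. For these, $\int_{x-s}^{x+s}|u|^2\le L^2s/t$ for all $s>0$.

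The Riccati equation for \eqref{dirac} reads
\[
f_-(x,z)=\int_0^\infty e^{izs}\,(u-\bar uf_-^2)(x-s)\,ds,
\]
and $f_+$ satisfies the reflected one. Let $z=\xi_0+iy$. Since $|f_\pm|\le1$, the Cauchy--Schwarz inequality gives
\[
|f_\pm(x\pm s,z)|\le\frac{2L\sqrt{1+ys}}{y\sqrt t},\qquad s\ge0 .
\]
Inserting this into the equation, we obtain
\begin{equation}\label{born}
\Big|f_-(x,z)-\int_0^\infty e^{izs}u(t,x-s)\,ds\Big|\le\frac{CL^3}{(y\sqrt t)^3}.
\end{equation}

Fix a large $R\ge4L$ and take $z=\xi_0+iR/\sqrt t$. Then \eqref{const} holds with $y_1=R/\sqrt t$. Letting $t\to\infty$ and then $y_0\to0$ in \eqref{const} and \eqref{val}, we get $\Theta_t(z)=\Delta(0)J_t+o(1)$. The vector $p_-(z)$ is proportional to $\Theta_t(z)p^0_-(iR)$. Put $w_t=We^{-i\nu\log t}$. By \eqref{masy} and \eqref{W},
\[
\sqrt2Re^{-it\xi_0^2}f_-(x,z)=w_t(\xi_0)+O(R^{-2})+o(1).
\]
On the other hand, the substitution $s=\tau\sqrt t/R$ shows that $\sqrt2Re^{-it\xi_0^2}$ times the integral in \eqref{born} equals
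\[
\int_0^\infty e^{-\tau+i\tau^2/4R^2}\,v_t\Big(\xi_0-\frac\tau{2R\sqrt t}\Big)d\tau=Kv_t(\xi_0)+O(LR^{-2}),
\]
where $Kv(\xi)=\int_0^\infty e^{-\tau}v(\xi-\tau/(2R\sqrt t))\,d\tau$. Thus for a.e.\ $\xi_0$ and all large $R$,
\begin{equation}\label{pt}
\limsup_{t\to\infty}\one_{\Lambda_t(\xi_0)\le L}\,|Kv_t-w_t|(\xi_0)\le C(\xi_0,L)R^{-2}.
\end{equation}

\emph{Step 4: convergence in $L^2$.} Let $t\to\infty$ along a sequence. By \eqref{trace}, $\|Kv_t\|_2\le\|v_t\|_2=\|w_t\|_2=\|W\|_2$. We also have $|Kv_t|\le C\Lambda_t$ and $|\{\Lambda_t>L\}|\le CL^{-2}$.

Given $\varepsilon>0$, choose $L$ and a bounded interval $I$ so that the $L^2$ norm of $W$ on $\{\Lambda_t>L\}\cup(\R\setminus I)$ is at most $\varepsilon$ for all $t$. On the complementary set apply \eqref{pt}, Fatou's lemma and dominated convergence. As $\varepsilon$ is arbitrary,
\[
\lim_{R\to\infty}\limsup_{t\to\infty}|\langle w_t-Kv_t,w_t\rangle|=0 .
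\]
Since $\|Kv_t-w_t\|_2^2\le2\Re\langle w_t-Kv_t,w_t\rangle$, the same holds for $\|Kv_t-w_t\|_2$.

Finally, $K$ is a Fourier multiplier with a symbol of the form $1/(1+i\eta)$, $\eta$ real. Therefore
\[
\|v_t-Kv_t\|_2^2=\|v_t\|_2^2-\|Kv_t\|_2^2\le2\|W\|_2\|Kv_t-w_t\|_2 .
\]
This proves \eqref{fs}.
\end{proof}

\section{Solution of the final state problem}

We first check that weighted initial values, and Sobolev final states, lead to tame data. Write $d_hg=g(\cdot+h)-g$.

\begin{proposition}\label{wt}
If $q\in L^{2,\sigma}$ for some $\sigma>0$, then the solution is tame.
\end{proposition}

\begin{proof}
The matrix $S[q]=\left[\begin{smallmatrix}\bar a&b\\\bar b&a\end{smallmatrix}\right]$ is multiplicative under concatenation of potentials. This is classical for smooth compactly supported pieces and extends by continuity. Thus $S[q]=S^+_RS_RS^-_R$, where the factors correspond to $x>R$, $|x|<R$ and $x<-R$. Let $R$ run over the numbers $2^j$, $j\ge0$, and put
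\[
\epsilon_R=\min(1,\|S_R^+-I\|+\|S_R^--I\|).
\]
By \eqref{h3}, $\|\epsilon_R\|_2\le CR^{-\sigma}$. Hence for a.e.\ $\xi_0$ both $\epsilon_R$ and its maximal function are $O(R^{-\sigma/2})$ at $\xi_0$. In particular $S_R(\xi_0)$ is bounded in $R$.

The transfer matrix $T(x,\xi)$ of \eqref{dirac} from $0$ to $x$ satisfies $\|T(x,\xi)\|\le\|\Psi(x,\xi)/a\|\,\|\Psi(0,\xi)\|$. The norm of $\Psi(x,\cdot)/a$ in $L^2(dP_i)$ is bounded in $x$, by \eqref{h3}. So Fubini's theorem gives, for a.e.\ $\xi_0$,
\[
\int_{-R}^R\|T(x,\xi_0)\|^2dx+\|T(\pm R,\xi_0)\|^2\le CR^2 .
\]
By variation of constants, $\|S_R(\xi)-S_R(\xi_0)\|\le CR^4|\xi-\xi_0|$ when $R^2|\xi-\xi_0|\le1$. For small $y$ choose $R$ comparable to $y^{-1/5}$. Then for $|\xi-\xi_0|<y$,
\[
\min(1,\|S[q](\xi)-S[q](\xi_0)\|)\le C\big(\epsilon_R(\xi)+\epsilon_R(\xi_0)+y^{1/5}\big).
\]
The mean value of the right side over this interval is $O(y^{\sigma/10}+y^{1/5})$.
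\end{proof}

\begin{lemma}\label{sing}
Let $0<s\le1$, $p\in\{1,2\}$, $\nu\in L^1$, and $\|d_h\nu\|_1+\|d_h\nu\|_p\le C|h|^s$. Then the limit \eqref{Phi} exists a.e. If $g=\Phi$ or $g=\Im\log a$, then
\[
\|d_\eta g\|_{L^p+L^2}\le C|\eta|^s\log(1/|\eta|),\qquad|\eta|<1/2 .
\]
\end{lemma}

\begin{proof}
We have
\[
\Phi(\xi)=\int_{|h|<1}\frac{d_h\nu(\xi)}{|h|}\,dh+\int_{|h|>1}\frac{\nu(\xi+h)}{|h|}\,dh ,
\]
with absolute convergence a.e. The same formula with $-h$ in the denominators gives $\Im\log a$. For the first integral use $\|d_\eta d_h\nu\|_p\le C\min(|h|,|\eta|)^s$. The second is a convolution with an $L^2$ kernel, so Young's inequality applies.
\end{proof}

\begin{theorem}\label{fsp}
Let $W\in H^s(\R)$, $s>0$. Put $\nu=|W|^2$, and define $b$ by \eqref{Phi} and \eqref{W}. The tame solutions with final state $W$ are precisely the solutions with $u(0)\in\cF(b)$, and there is at least one. The following are equivalent:
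\begin{itemize}
\item[(i)] there is exactly one tame solution with final state $W$;
\item[(ii)] $\cF(b)$ consists of one point;
\item[(iii)] $\mu(b/a)+\mu(-\bar b/a)=\|W\|_2^2$.
\end{itemize}
They hold under condition \eqref{dexp}. If $W$ is bounded, the solution has $u(0)\in L^{2,\sigma}$ for all $\sigma<\min(s,1)$.
\end{theorem}

\begin{proof}
We may assume $s\le1$. Lemma \ref{sing} applies with $p=1$. So each of the functions $g=W,\ \Phi,\ \Im\log a$ satisfies $\|d_hg\|_{L^1(I)}\le C_I|h|^{s/2}$ on bounded intervals $I$. It follows that
\[
\sum_{j\ge1}2^{j(1+s/4)}\int_{|h|<2^{-j}}|d_hg(\xi)|\,dh<\infty
\]
for a.e.\ $\xi$, so these functions are tame. Hence $a$ and $b$, which are smooth functions of them, are tame. Also $1+|b|^2=e^{2\pi\nu}$.

By Proposition \ref{comp}, $\cF(b)\neq\emptyset$. By Theorem \ref{zm}, each of its elements generates a solution with final state $W$. Conversely, if a tame solution has final state $W$, then \eqref{W} first gives $\nu=|W|^2$ and then determines its data as $b$. The equivalences are Theorem \ref{aak}. Since $|a|=e^{\pi|W|^2}$, condition \eqref{dexp} is the hypothesis of Theorem \ref{david}.

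Let $W$ be bounded. Lemma \ref{sing} with $p=2$ shows that $\rho=b/a\in H^\sigma(\R)$ for all $\sigma<s$. Apply \eqref{mass} to the translates of $q$. For $x>0$,
\[
\int_x^\infty|q|^2=\mu(e^{ix\xi}\rho)\le\frac{\|P_-(e^{ix\xi}\rho)\|_2^2}{2\pi(1-\|\rho\|_\infty^2)}\le Cx^{-2\sigma}.
\]
The left tail is treated by reflection.
\end{proof}

Thus every bounded $W\in H^s$, $s>0$, and in particular every $W\in H^s$, $s>1/2$, is the final state of exactly one solution with initial value in $\bigcup_{\sigma>0}L^{2,\sigma}$.

\section{Singular factors and failure of uniqueness}

The examples arise by moving a point mass from one Weyl function to the other. A Herglotz function is an analytic map of $\C_+$ into itself.

\begin{proposition}\label{split}
Let $m$ be a Herglotz function with $m=i+O(1/z)$ at infinity and $\log\Im m\in L^1(\R)$. Suppose that $m+\tau_0/z$ is also a Herglotz function for some $\tau_0>0$. For $|\tau|\le\tau_0$ put
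\[
m_\pm=m\pm\frac\tau z,\qquad f_\pm=\frac{m_\pm-i}{m_\pm+i}.
\]
These pairs correspond, at $x=0$, to distinct potentials in $L^2$ with the common data $b=-i\Re m/\Im m$.
\end{proposition}

\begin{proof}
On $\R$ we have $1-|f_\pm|^2=4\Im m/|m_\pm+i|^2$. Its logarithm is locally integrable and is $O(\xi^{-2})$ at infinity, so Theorem \ref{sw} applies. Let $E$ be the outer function with $|E|^2=\Im m$ and $E(i\infty)=1$. Then
\[
a_\pm=\frac{m_\pm+i}{2iE},\qquad b_\pm=\frac{m_\pm-i}{2iE},\qquad b=b_-\bar a_+-a_-\bar b_+=\frac{m_-+\bar m_+}{2i|E|^2},
\]
and $m_-+\bar m_+=2\Re m$ on $\R$.
\end{proof}

The quotient \eqref{theta} of two such potentials is $I+\frac{\tau-\tau'}{2iz}\left[\begin{smallmatrix}1&-1\\1&-1\end{smallmatrix}\right]$. This is an elementary Arov-singular factor, with its pole on the real line.

\begin{lemma}\label{reg}
Let $b$ be smooth off the origin. Assume that $b/|b|$ is constant on each side of $0$ near $0$, that $|b|\ge1$ there, and that $|b|\le C/|\xi|$ and $|b'/b|\le C/|\xi|$ there. Assume also that $|b|+|\xi b'|\le C/|\xi|$ at infinity. Then $a$ and $b$ are tame, and the function \eqref{W} lies in $H^s$ for all $s<1/2$.
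\end{lemma}

\begin{proof}
Both $a$ and $b$ are smooth off the origin, hence tame. Write $W=Ve^{-i\Phi}$. Near $0$ the functions $V$ and $\nu$ are $O(\log^C(1/|\xi|))$, and their derivatives are $O(|\xi|^{-1}\log^C(1/|\xi|))$. Away from $0$ they belong to $H^1$. Therefore $\|d_hV\|_2$, $\|d_h\nu\|_2$ and $\|d_h\nu\|_1$ are $O(|h|^s)$ for every $s<1/2$. By Lemma \ref{sing}, so is $\|d_h\Phi\|_2$. Finally,
\[
\|d_hW\|_2\le\|d_hV\|_2+2\|V\|_{L^2(-|h|,|h|)}+\|d_h\Phi\|_2\sup_{|\xi|>|h|}|V| ,
\]
and this is $O(|h|^s)$ for every $s<1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $m=i-1/z$, $\tau_0=1$ and $\tau=2k-1$ in Proposition \ref{split}. Then $b=i/\xi$, and
\[
a_\pm=1+\frac{ik_\pm}z,\qquad b_\pm=\frac{ik_\pm}z,\qquad k_-=k,\quad k_+=1-k .
\]
To identify the potential, let $n(x)=|q_k(x)|$. For $x>0$ we have $q_k=-n$ and $n'=-n^2$, so $e^{izx/2}(1+in/z,\ in/z)$ solves \eqref{dirac}. For $x<0$ we have $q_k=n$ and $n'=n^2$, so $e^{-izx/2}(in/z,\ 1+in/z)$ solves it. Since $n(\pm0)=k_\pm$, the potential is $q_k$.

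Thus all $q_k$ have the data $i/\xi$. Lemma \ref{reg} and Theorem \ref{zm} give the assertions for $t\to+\infty$. As $q_k$ is real, $u_k(-t)=\overline{u_k(t)}$, which covers $t\to-\infty$.
\end{proof}

\begin{theorem}\label{sharp}
For every $\gamma\in(0,\pi)$ there is a compactly supported $W\in\bigcap_{s<1/2}H^s$ with
\[
\int\exp\big(e^{\gamma|W|^2}\big)\frac{d\xi}{1+\xi^2}<\infty
\]
that is the final state of a continuum of tame solutions.
\end{theorem}

\begin{proof}
Choose $1<r<\pi/\gamma$. Let $\vartheta$ be odd, smooth off $0$ and supported in $[-\frac12,\frac12]$, with $0\le\vartheta<\pi/2$ for $\xi>0$ and $\tan\vartheta=\log^r(1/\xi)$ for small $\xi>0$. Put
\[
m(z)=i\exp\Big(\frac1\pi\int\frac{\vartheta(\xi)\,d\xi}{\xi-z}\Big).
\]
This is a Herglotz function with boundary argument $\pi/2+\vartheta$. Since $m=i+O(z^{-2})$ and $\Im m=|m|\cos\vartheta$, we have $\log\Im m\in L^1$. Next,
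\[
\log\frac{m(iy)}i=\frac1\pi\int\frac{|\xi\vartheta|\,d\xi}{\xi^2+y^2}\ge\log\frac1y-\frac1\pi\int_{-1}^1\Big(\frac\pi2-|\vartheta|\Big)\frac{d\xi}{|\xi|},
\]
and the last integral converges because $r>1$. So the measure representing $m$ has an atom at $0$, and Proposition \ref{split} applies with $b=i\tan\vartheta$.

By Lemma \ref{reg} and Theorem \ref{zm}, the resulting solutions are tame and have a common final state $W\in\bigcap_{s<1/2}H^s$. It vanishes where $b$ does. Finally, $e^{\gamma|W|^2}=|a|^{\gamma/\pi}=o(\log(1/|\xi|))$ as $\xi\to0$.
\end{proof}

\section{Widom's formula and the critical weight}

The condition $\int|x||q|^2<\infty$ is the counterpart of the Golinskii--Ibragimov condition $\sum n|a_n|^2<\infty$ used in \cite{GKPY}. It enters through a classical determinant identity; compare \cite{Dy} and \cite[Section 6]{GKPY}.

\begin{lemma}\label{widom}
If $q\in L^{2,1/2}$, then at $x=0$
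\[
\int|b_+|^2d\xi\le2\pi M_+\exp\int_0^\infty x|q|^2dx .
\]
\end{lemma}

\begin{proof}
By Fatou's lemma we may assume $q\in C_c^\infty(0,\infty)$. Then $\rho=b/a=\int\varphi(s)e^{-is\xi}ds$ with $\varphi$ in the Schwartz class, and $\|\rho\|_\infty<1$. After a Fourier transform, $\cH_x=\cH_{e^{ix\xi}\rho}$ is the operator in $L^2(0,\infty)$ with kernel $\varphi(x+s+s')$. Hence
\[
\partial_x(\cH_x\cH_x^*)=-\langle\cdot,\varphi_x\rangle\varphi_x,\qquad\varphi_x=\varphi(x+\cdot).
\]
By \eqref{mass},
\[
\partial_x\log\det(I-\cH_x\cH_x^*)=\langle(I-\cH_x\cH_x^*)^{-1}\varphi_x,\varphi_x\rangle=\mu(e^{ix\xi}\rho)=\int_x^\infty|q|^2 .
\]
Integrating over $(0,\infty)$, we obtain Widom's formula and the bound
\[
1-\|\cH_0\|_{\rm op}^2\ge\det(I-\cH_0\cH_0^*)=\exp\Big(-\int_0^\infty x|q|^2dx\Big).
\]
By \eqref{form} and \eqref{mass}, $(1-\|\cH_0\|_{\rm op}^2)\|b_+\|_2^2\le2\pi M_+$.
\end{proof}

\begin{theorem}\label{crit}
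Let $u(0)\in L^{2,1/2}$, and let $\tilde u$ be any tame solution. If
\[
\liminf_{t\to+\infty}\|u(t)-\tilde u(t)\|_2=0,
\]
then $u=\tilde u$. For $\sigma>0$, the map $q\mapsto W$ is one to one on $L^{2,\sigma}$ if and only if $\sigma\ge1/2$.
\end{theorem}

\begin{proof}
By Proposition \ref{wt} and Theorem \ref{zm}, the two solutions have final states $W$ and $\tilde W$. The hypothesis and \eqref{fs} give $|W|=|\tilde W|$, and then $W=\tilde W$. By \eqref{W} the scattering data coincide.

Lemma \ref{widom} and its reflection show that $\Psi\in L^2(dP_i)$. By \eqref{h1}, $\tilde\Psi/a\in L^2(dP_i)$. So the quotient \eqref{theta} lies in $L^1(dP_i)$, and it is constant by the Liouville argument. Thus $u=\tilde u$.

For $\sigma<1/2$ the potentials \eqref{qk} belong to $L^{2,\sigma}$, and Theorem \ref{main} applies.
\end{proof}

\begin{remark}
Two points are not settled here. Our uniqueness statements compare tame solutions only, and they leave open whether a non-tame $L^2$ solution can have the same final state. Also, we have uniqueness for all $W\in H^s$ when $s>1/2$, and counterexamples when $s<1/2$, but we do not decide the case of an unbounded $W\in H^{1/2}$ that violates \eqref{dexp}.
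\end{remark}

\end{document}
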